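\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\Ps}{\mathbb P}
\newcommand{\GV}{\mathsf{GV}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The Castelnuovo bound conjecture]{The Castelnuovo bound conjecture for Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective Calabi-Yau threefold of Picard number one and degree $n$. We prove that every one-dimensional closed subscheme $C\subset X$ of degree $d$ satisfies $p_a(C)\leq \frac{d^2}{2n}+\frac d2+1$. It follows that the Gopakumar-Vafa invariant $\GV_{g,d}$ vanishes for $g>\frac{d^2}{2n}+\frac d2+1$. This is the Castelnuovo bound conjecture, with no restriction on $X$ or on $d$.
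\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective Calabi-Yau threefold (i.e. $\omega_X\cong\cO_X$ and $h^1(X,\cO_X)=0$) of Picard number one. Let $H$ be the ample generator of its N\'eron-Severi group modulo torsion, and set $n=H^3$. Degrees of curves are taken with respect to $H$. The following vanishing of the Gopakumar-Vafa invariants of $X$ originates in physics \cite{HKQ}; we take its formulation from \cite[Conjecture 1.1]{Liu}.

\smallskip
{\bf Conjecture} (Castelnuovo bound conjecture). {\it $\GV_{g,d}=0$ whenever $g>\frac{d^2}{2n}+\frac d2+1$.}

\smallskip
The conjecture follows from the conjectural Bayer-Macr\`i-Toda inequality \cite{MS,LR,AFKPS}, and in this way it was obtained for some particular threefolds, beginning with the quintic \cite{LR}. For arbitrary $X$, bounds with the right quadratic term were found for $d\gg0$ in \cite{Liu,DRS1}. Di Gennaro, Rapagnetta and Sabatino \cite{DRS2} proved the conjecture for $d\gg n$ on the five families of complete intersections in projective space. Li, Liu, Perry and Zhao \cite{LLPZ} proved it for all $X$ and $d$ up to the additive constant $660\,m^{8/3}n$, where $mH$ is very ample. Here we prove the conjecture as stated.

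\begin{theorem}\label{GV}
Let $X$ be a smooth complex projective Calabi-Yau threefold of Picard number one and degree $n$. For every $d\geq1$ we have:
$$
g>\frac{d^2}{2n}+\frac d2+1\quad\implies\quad \GV_{g,d}=0.
$$
\end{theorem}

As in \cite{LR,Liu}, Theorem \ref{GV} is deduced from a bound for the genus.

\begin{theorem}\label{genus}
Let $X$ be as in Theorem \ref{GV}, and let $C\subset X$ be a closed subscheme of dimension $1$ and degree $d$. Then we have:
\begin{equation}\label{bound}
p_a(C)\leq\frac{d^2}{2n}+\frac d2+1.
\end{equation}
\end{theorem}

\begin{remark}
$(i)$ We do not assume that $H$ is very ample or base point free, nor that $\operatorname{Pic}X$ is torsion-free.

\smallskip
$(ii)$ On every $X$ the bound is attained in each degree $kn$, $k\geq2$, by the complete intersection of a member of $|H|$ with a member of $|kH|$. We do not classify the extremal curves. For complete intersections and $d\gg n$ this is done in \cite{DRS2}.

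\smallskip
$(iii)$ A threefold of Picard number one with $\omega_X\cong\cO_X$ and $h^1(X,\cO_X)>0$ is abelian. In that case (\ref{bound}) follows from \cite{BMS} and \cite{MS,LR}.
\end{remark}

The proof goes as follows. As in \cite{LLPZ}, we reduce modulo a large prime $p$ and pull back by Frobenius. For the resulting curve $C^{[p]}$ an asymptotic form of the Bayer-Macr\`i-Toda inequality is enough, but $C^{[p]}$ may have a large intersection with some divisor of degree less than $p$. Since the ideal of $C^{[p]}$ is stable under derivations, this intersection is controlled by the Jacobian ideal of the reduced divisor (Lemma \ref{derivation}; derivations are used in a similar way in Monsky's work on syzygy gaps \cite{Mo}). By adjunction, this control is sufficient except for very singular surfaces numerically equivalent to $H$. We treat these in Section 3, using Bogomolov's inequality for logarithmic vector fields, Clifford's theorem, and the cone theorem for surfaces. Section 4 deals with arbitrary divisors, and Sections 5 and 6 finish the proofs.

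\section{Notations and preliminary results}

For a closed subscheme $Z$ of dimension $\leq1$ set $e(Z)=-\chi(\cO_Z)$. Set $B(d)=\frac{d(d+n)}{2n}$, so that (\ref{bound}) reads $e(C)\leq B(d)$.

\smallskip
$(i)$ {\it Reduction modulo $p$}. Suppose that (\ref{bound}) fails for a curve of degree $d_0$. We have $h^{1,1}(X)=1$, because $h^2(\cO_X)=0$. By Yau's theorem $T_X$ is a direct sum of parallel stable subbundles. Each summand gives a parallel $(1,1)$-form, so $T_X$ is slope stable. Fix $b\geq4$ such that $bH$ is very ample and $T_X(bH)$ is globally generated.

Spread out $X$, $H$ and the curve over a smooth finitely generated $\mathbb Z$-algebra. Until the end of Section 5, $X$ denotes a geometric closed fibre of characteristic $p\gg0$. After shrinking the base we may assume:

\smallskip
$\bullet$ $\omega_X\cong\cO_X$, $h^2(\cO_X)=0$, $h^1(\Omega^1_X)=1$, $T_X$ is slope stable, and $b$ is as above;

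$\bullet$ every divisor is numerically an integral multiple of $H$ (line bundles lift to characteristic zero, since $h^2(\cO_X)=0$);

$\bullet$ every $L\equiv H$ has $h^0(L)=h$, where $12h=2n+c_2(X)\cdot H$ (Kodaira vanishing holds by \cite{DI}).

\smallskip
{\it We fix a counterexample $C\subset X$ to (\ref{bound}) of least degree $d\leq d_0$}. We may assume that $\cO_C$ is pure. The constants implied by $O(\cdot)$ depend only on the complex threefold and on $d_0$, and not on $p$. Thus, if an integer is at most $\xi+O(p^{-1/2})$, with $\xi$ in a finite set independent of $p$, then it is at most $\xi$.

\smallskip
$(ii)$ {\it Residual schemes and Frobenius powers}. Let $\dim Z\leq1$, let $D\equiv kH$ be an effective divisor, and let $Z'\subset Z$ be defined by $(\mathcal I_Z:\mathcal I_D)$. The sequence $0\to\cO_{Z'}(-D)\to\cO_Z\to\cO_{Z\cap D}\to0$ gives
\begin{equation}\label{residual}
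\deg Z=\deg(Z\cap D)+\deg Z',\qquad e(Z)=e(Z\cap D)+e(Z')+k\deg Z'.
\end{equation}
In particular $\deg(Z\cap(D+D'))=\deg(Z\cap D)+\deg(Z'\cap D')$, so $\deg(Z\cap D)$ is subadditive in $D$.

Let $Z^{[p]}$ be defined by the $p$-th powers of the equations of $Z$. Frobenius is flat and multiplies $\ch_i$ by $p^i$, and $e(Z)=\ch_3(\mathcal I_Z)$. Hence $\deg Z^{[p]}=p^2\deg Z$ and $e(Z^{[p]})=p^3e(Z)$. We set
$$
\Phi(D)=\deg(C^{[p]}\cap D).
$$

\smallskip
$(iii)$ {\it Tilt stability}. For $\beta\in\mathbb R$ set $v_i(E)=H^{3-i}\cdot(e^{-\beta H}\ch E)_i/n$ and $\Delta=v_1^2-2v_0v_2$. Slopes of sheaves are normalized so that the polarization has slope $1$. Since $\mu_{\max}(\Omega_X^1)=0$, semistable sheaves on $X$ are strongly semistable \cite{MR}. For a semistable torsion-free sheaf $G$ of rank $r$ and slope $\mu$, we use three theorems of Langer.

\smallskip
(L1) On $X$ one has $\Delta(G)\geq0$ \cite[Theorem 3.2]{La1}. In particular $h\geq n/6$.

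(L2) For a general $\Sigma\in|bH|$, the ranks and slopes of the Harder-Narasimhan factors of $G|_\Sigma$ satisfy $\sum r_i(\mu_i-\mu)^2=O(\Delta(G)/r)$ \cite[Theorem 3.1]{La1}.

(L3) On $V=X$, $\Sigma$ or $\Ps^2$ one has $h^0(G)=O\big(r(\max\{\mu,0\}+\log 2r)^{\dim V}\big)$ \cite[Theorem 3.3]{La2}.

\smallskip
Let $\operatorname{Coh}^\beta$ be the category of complexes with cohomology in degrees $-1$ and $0$ such that $\mu_{\max}(\mathcal H^{-1})\leq\beta<\mu_{\min}(\mathcal H^0)$. Given (L1), the slope $\nu_{\alpha,\beta}=(v_2-\frac{\alpha^2}2v_0)/v_1$ on $\operatorname{Coh}^\beta$ has the following standard properties (\cite{BMT}, \cite[Section 3 and Appendix B]{BMS}; see \cite{LM} for arbitrary characteristic).

\smallskip
$\bullet$ Semistable objects have $\Delta\geq0$. Line bundles, or their shifts, are always stable. Ideal sheaves of curves (for $\beta<0$) and torsion-free sheaves of rank one on integral surfaces are semistable for $\alpha\gg0$.

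$\bullet$ The non-vertical numerical walls of $E$ are nested semicircles with apex on the curve $\nu_{\alpha,\beta}(E)=0$, and semistability is constant along each of them. Where $E$ ceases to be semistable there is an exact sequence $0\to E'\to E\to E''\to0$ of objects which are semistable of the same slope along the wall, with $\Delta(E'),\Delta(E'')<\Delta(E)$.

$\bullet$ If $v_0(E')>v_0(E)\geq0$, the square of the radius of this wall is at most $\Delta(E)/\big(4v_0(E')(v_0(E')-v_0(E))\big)$ \cite[Lemma 2.4]{MS}.

\smallskip
Inequalities of the next kind, with a smaller error term, are proved in \cite{LLPZ,Re}. We include a proof of the weak form that we need, uniform in $p$. Its first step is the induction of \cite[Section 5]{BMS}.

\begin{proposition}\label{weak}
If $\alpha\geq1$ and $E$ is $\nu_{\alpha,\beta}$-semistable with $\nu_{\alpha,\beta}(E)=0$, then
$$
v_3(E)\leq\frac{\alpha^2}6v_1(E)+O\big(v_1(E)^{5/2}\big).
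$$
\end{proposition}

\begin{proof}
Along the curve $\nu_{\alpha,\beta}(E)=0$ we have $v_1^2=\Delta+\alpha^2v_0^2$ and $\frac{d}{d\alpha}(v_3-\frac{\alpha^2}6v_1)=-\alpha\Delta/3v_1$. So we may decrease $\alpha$ until we reach either $\alpha=1$ or a wall. At a wall the inequalities for $E'$ and $E''$ imply the one for $E$, with the same constant. By induction on $n\Delta\in\mathbb N$ we may assume $\alpha=1$, and after a twist $0\leq\beta<1$. Set $v=v_1(E)$. Then $v\geq\max\{1,|v_0(E)|\}$.

Comparing $E$ with $\cO_X(t)$ and $\cO_X(-t)[1]$, and using Serre duality, we get $H^0(E(-t))=H^2(E(t))=0$ for $t\geq2$. Hence
$$
nv_3(E)+O(v)=\chi(E(2))\leq h^0(E(2)),
$$
and $H^0(E(2))$ injects into $H^0(E(2)|_\Sigma)$. For a sheaf $G$, the rank of the map $H^0(G(t))\to H^0(G(t)|_\Sigma)$ is $\varrho(G,t)=h^0(G(t))-h^0(G(t-b))$. Multiplication by a general section of $bH$ shows that $\varrho(G,t)\leq\varrho(G,t+b)$. With $K=\mathcal H^{-1}(E)$ and $Q=\mathcal H^0(E)$ we obtain
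\begin{equation}\label{twoterms}
h^0(E(2))\leq h^1(K(2)|_\Sigma)+\varrho(Q,2).
\end{equation}

Since $E\in\operatorname{Coh}^{\beta'}$ for $|\beta'-\beta|<1$, the torsion-free Harder-Narasimhan factors of $K$ and $Q$ have $|\mu_i-\beta|\geq1$. Moreover $\sum r_i|\mu_i-\beta|\leq v$. The semistability of $E$ gives $v_2(K)\geq0$, and $v_2(Q/Q')\geq0$ for every torsion subsheaf $Q'\subset Q$. The factors $K_i$ of $K$ satisfy
$$
2v_2(K)+\sum\Delta(K_i)/r_i=\sum r_i(\mu_i-\beta)^2\leq v^2.
$$
By (L2), (L3) and duality, $h^0$ and $h^2$ of $K(2)|_\Sigma$ are $O(v^2)$. As $\chi(K(2)|_\Sigma)=bn\,v_2(K)+O(v)$, the first term on the right of (\ref{twoterms}) is $O(v^2)$. We also get
\begin{equation}\label{torsion}
v_2(Q')\leq v_2(Q)=v_2(E)+v_2(K)=O(v^2).
\end{equation}

Let $Q_1\subset Q$ be the largest subsheaf of dimension $\leq1$, let $Q_2$ be the torsion of $Q/Q_1$, and let $Q_3$ be the torsion-free quotient. By (\ref{torsion}), $Q_1|_\Sigma$ has length $O(v^2)$. Apply the monotonicity of $\varrho$ first to $Q/Q_1$ and then to $Q_2$. For $M=\lceil v^{1/2}\rceil$ and $M'=\lceil v^{3/2}\rceil$ this gives
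$$
\varrho(Q,2)\leq O(v^2)+\frac{h^0(Q_3(2+Mb))}M+\frac{h^0(Q_2(2+M'b))}{M'}.
$$
By (L3) the first numerator is $O(v^3+vM^3)$.

For the second, embed $X$ by $|bH|$ and push $Q_2(2)$ forward to $\Ps^2$ by a general projection. We get a torsion-free sheaf $P$ of rank $O(v)$, whose structure of $\cO_X$-module is given by maps $P\to P(1)$. Cut its Harder-Narasimhan filtration at the first place, after all positive slopes, where the slope drops by more than $1$ (take all of $P$ if there is none). This subsheaf comes from a subsheaf of $Q_2(2)$, so its degree is at most $O(v^2)$ by (\ref{torsion}). Its slopes are $\geq-\operatorname{rk}P$. Hence the factors of $P$ satisfy $\sum r_i\max\{\mu_i,0\}=O(v^2)$, and by (L3) the second numerator is $O(v^4+vM'^2)$. Therefore $\varrho(Q,2)=O(v^{5/2})$.
\end{proof}

The walls in the next statement are those studied in \cite{MS,LR}.

\begin{corollary}\label{blocks}
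Let $Z\subset X$ be a closed subscheme of dimension $\leq1$.

\smallskip
(1) If $Z$ lies on an integral surface $S\equiv kH$ and $\deg Z=knc$, then
$$
e(Z)/n\leq\tfrac12(kc^2+k^2c)+O(k^{5/2}).
$$

(2) If $\deg Z=ny^2$ with $y>0$, and $\deg(Z\cap S)<kny$ for every $k$ and every integral surface $S\equiv kH$, then $e(Z)/n\leq y^3+O(1+y^{5/2})$.
\end{corollary}

\begin{proof}
(1) A destabilizing subobject of $\mathcal I_{Z/S}$ has positive rank, so all walls have radius $\leq k/2$. Apply Proposition \ref{weak} with $\alpha=\max\{1,k/2\}$ and $\beta=-c-k/2$, where $v_3=k^3/24+e(Z)/n-\frac12(kc^2+k^2c)$.

(2) Consider the numerical wall of $\mathcal I_Z$ with endpoints $-2y$ and $-y$, and suppose that $\mathcal I_Z$ is destabilized along a larger wall. The subobject is a torsion-free sheaf, of rank one by the bound on the radius. So it is $\mathcal I_{Z''}(-D)\subset\mathcal I_Z$, with $D\equiv kH$ effective and $0<k<y$. Since $\deg Z-\deg Z''\leq\deg(Z\cap D)<kny$, the centre of the wall is
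$$
-\frac k2-\frac{\deg Z-\deg Z''}{kn}>-\frac32y,
$$
which is absurd for a larger wall. If $y\geq2$, apply Proposition \ref{weak} at $(\alpha,\beta)=(\frac12y,-\frac32y)$, where $v_3-\frac{\alpha^2}6v_1=e(Z)/n-y^3$. If $y<2$, apply it at $\alpha=1$.
\end{proof}

\smallskip
$(iv)$ {\it Singular surfaces}. Let $S\equiv kH$ be a reduced surface, with normalization $\pi:\tilde S\to S$. Let $\mathfrak C\subset\tilde S$ be the conductor divisor, and let $R$ be the divisor of zeros of $\pi^*\Omega_X^2\to\omega_{\tilde S}$. The Jacobian ideal $J\subset\cO_S$ is defined by the surjection $T_X\to J(S)$. Since $J\omega_S$ is the image of $\Omega_X^2$, in codimension one we have (compare with \cite{Pi})
\begin{equation}\label{piene}
J\cO_{\tilde S}=\cO_{\tilde S}(-\mathfrak C-R).
\end{equation}

Let $\eta$ be the generic point of a curve on $S$. {\it Sums over such points are always weighted by the degree of the curve}. Let $f$ be an equation of $S$ at $\eta$, let $m$ be the multiplicity of $A=\cO_{X,\eta}/(f)$, and let $\tilde A$ be its normalization. Set
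$$
\delta_\eta=\len(\tilde A/A),\qquad\kappa_\eta=\len(\tilde A/J\tilde A).
$$
The conductor has colength $2\delta_\eta$ in $\tilde A$, and $\kappa_\eta=\len A/(\partial f)$ for a general derivation $\partial$. Applying a general section of $T_X(bH)$ to the equation of $S$, we find
\begin{equation}\label{large}
\textstyle\sum_\eta\kappa_\eta\leq k(k+b)n.
\end{equation}

Let $\Gamma\subset\tilde S$ be a curve over $\eta$, along which the maximal ideal of $A$ has order $a$. Blowing up $\eta$ shows that
\begin{equation}\label{conductor}
\operatorname{ord}_\Gamma\mathfrak C\geq a(m-1),\qquad\text{and so}\qquad 2\delta_\eta\geq m(m-1).
\end{equation}
Assume now $k\leq b$. Then $m<p$ by (\ref{large}), so $\Gamma\to\pi(\Gamma)$ is separable and $\operatorname{ord}_\Gamma R=a-1$. Hence $2\delta_\eta\leq\kappa_\eta\leq2\delta_\eta+m-1$, and therefore
\begin{equation}\label{cusp}
\kappa_\eta\leq\tfrac83\delta_\eta,\qquad\text{unless }(m,\delta_\eta,\kappa_\eta)=(2,1,3).
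\end{equation}
In the exceptional case we call $\eta$ a {\it cusp}.

Let $S$ be integral, and let $Y$ be the minimal resolution of $\tilde S$. By the negativity lemma, $S|_Y-K_Y$ is equivalent to the strict transform of $\mathfrak C$ plus an effective exceptional divisor. Every $(-1)$-curve on $Y$ has positive degree. By the cone theorem for surfaces \cite[Theorems 1.24 and 1.28]{KM}, one of the following holds:

\smallskip
$\bullet$ $K_Y+H$ is nef;

$\bullet$ $Y=\Ps^2$, and $H$ is a line or a conic;

$\bullet$ $Y$ is a {\it scroll}, i.e. a $\Ps^1$-bundle over a curve of genus $q$, with fibre $\ell$ of degree $1$.

\smallskip\noindent
The number $(K_Y+H)\cdot H$ is respectively nonnegative, $-2$, or $2q-2$. So $\delta(S)=\sum_\eta\delta_\eta$ satisfies
\begin{equation}\label{delta}
2\delta(S)=k(k+1)n-(K_Y+H)\cdot H\leq k(k+1)n+2.
\end{equation}

Set $F=\mathcal I_{C\cap S/S}$ and $F^\vee=\mathcal Hom(F,\cO_S)$, both viewed as fractional ideals. Let $\tau_\eta$ be the colength of $FF^\vee\tilde A$ in $\tilde A$. Either $F_\eta$ is free and $\tau_\eta=0$, or $FF^\vee$ lies in the maximal ideal and $\tau_\eta\geq m$. As $F_\eta$ is isomorphic to a module between $A$ and $\tilde A$, the ideal $FF^\vee$ contains the conductor at $\eta$, so $\tau_\eta\leq2\delta_\eta$. Set
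$$
\sigma_\eta=\tau_\eta-\frac{\tau_\eta^2}{2\kappa_\eta}\qquad(\sigma_\eta=0\text{ if }\tau_\eta=0).
$$
Using (\ref{cusp}), and $\tau_\eta\in\{0,2\}$ at a cusp, we get
\begin{equation}\label{sigma}
\sigma_\eta\leq\frac{\tau_\eta}2+\frac{\kappa_\eta}8,\qquad\sigma_\eta\leq\frac{\tau_\eta}2+\frac{\delta_\eta}3\leq\frac43\delta_\eta.
\end{equation}

\smallskip
$(v)$ {\it Derivations}. Let $\eta$ be a generic point of $C$, and let $\Phi_\eta(D)$ be the length of $C^{[p]}\cap D$ at $\eta$.

\begin{lemma}\label{derivation}
(1) Let $D=\sum a_iS_i$, with $S_i$ distinct integral surfaces and $0<a_i<p$. Set $S=\sum S_i$. Then
$$
0\leq2\Phi_\eta(D)-\Phi_\eta(D-S)-\Phi_\eta(D+S)\leq\kappa_\eta(S).
$$

(2) Let $S$ be integral. There is a nonincreasing $\kappa_\eta$-Lipschitz function $c_\eta$ on $[0,1]$ such that $c_\eta(0)-c_\eta(1)\leq\tau_\eta$ and
$$
\Phi_\eta((i+1)S)-\Phi_\eta(iS)=p\,c_\eta(i/p)\qquad\text{for }0\leq i<p.
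$$
\end{lemma}

\begin{proof}
(1) We may discard the $S_i$ which do not contain $\eta$. Let $I$ be the ideal of $C$ at $\eta$, and let $f=\prod f_i$ and $G=\prod f_i^{a_i}$ be the equations of $S$ and $D$. Let $I_-\subset I_+$ be the images in $A$ of $(I^{[p]}:G/f)$ and $(I^{[p]}:G)$. Their colengths are $\Phi_\eta(D)-\Phi_\eta(D-S)$ and $\Phi_\eta(D+S)-\Phi_\eta(D)$. So we have to bound $\len(I_+/I_-)$.

For a general derivation $\partial$ set $w=\sum a_i(f/f_i)\partial f_i$. If $\xi G\in I^{[p]}$, then
$$
\partial(\xi G)=(f\,\partial\xi+w\xi)\,G/f\in I^{[p]}.
$$
Thus $wI_+\subset I_-$. On $S_i$ we have $w=a_i\,\partial f$. Hence $\len(I_+/wI_+)=\len(\tilde A/w\tilde A)=\kappa_\eta$.

(2) Define $c_\eta$ by linear interpolation, constant on $[1-1/p,1]$. By (1), only its total variation remains to be bounded. Let $I_i$ be the image of $(I^{[p]}:f^i)$ in $A$. Choose general $g\in F_\eta$ and $g'\in F_\eta^\vee$, and set $t=gg'$, so that $\len A/(t)=\tau_\eta$. Lifting $g$ and $t$ to $\cO_{X,\eta}$, we have $tI\subset(g,f)$. If $\xi f^{p-1}\in I^{[p]}$, then $t^p\xi f^{p-1}\in(g^p,f^p)$, so $t^p\xi\in(g^p,f)$. Therefore $t^pI_{p-1}\subset g^pA\subset I_0$, and $\len(I_{p-1}/I_0)\leq p\tau_\eta$.
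\end{proof}

\smallskip
$(vi)$ {\it Two elementary lemmas}. For a Lipschitz function $c$ on $[0,1]$ with mean $\bar c$, set $\gamma(u)=\int_0^uc-u\bar c$ and
\begin{equation}\label{W}
W(c)=\int_0^1(c^2+2nuc)\,du-\bar c^2-n\bar c=\int_0^1\big(\gamma(u)-nu(1-u)\big)(-c'(u))\,du.
\end{equation}
The second equality is an integration by parts. Notice that $W(c)=\Var(c+nu)-n^2/12$, where $\Var$ is the variance on $[0,1]$.

\begin{lemma}\label{variance}
Let $c$ be nonincreasing and $\kappa$-Lipschitz, with $c(0)-c(1)\leq\tau\leq\kappa$.

\smallskip
(1) We have $\gamma(u)\leq(\tau-\tau^2/2\kappa)\,u(1-u)$.

\smallskip
(2) Write $\kappa=2n+\rho$ and $\tau=2n-\mu$. If $\rho>0$, $\mu\geq0$ and $W(c)>0$, then
$$
W(c)\leq\frac{2n-\mu}{16n}\,\Theta,\qquad\text{where}\quad\Theta=\vartheta\rho(n-\mu)-\mu^2,\quad\vartheta=\frac{4n+3\rho}{3n+2\rho}.
$$
\end{lemma}

\begin{proof}
(1) We have $\gamma(u)=\int_0^1(\min\{u,t\}-ut)(-c'(t))\,dt$. For $0\leq\lambda\leq1$, the kernel exceeds $\lambda u(1-u)$ on an interval of length $1-\lambda$. So $\gamma(u)\leq u(1-u)\int_0^1\min\{\tau,\kappa(1-\lambda)\}\,d\lambda$.

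(2) Where it is positive, the right hand side increases with $\tau\leq2n$. So we may assume $\tau=c(0)-c(1)$. By (1) and (\ref{W}) we have $\tau>n$. Let $\tilde c$ have the same end values as $c$, slope $-\kappa$ on an interval with centre $u_0$, and slope $0$ elsewhere. The two extreme choices of $u_0$ bound $c$ from below and from above, so we may choose $u_0$ such that $\tilde c$ has mean $\bar c$.

The function $a=c+nu$ has slopes in $[n-\kappa,n]$. It crosses every value in $[a(1),a(0)]$ downwards, and every other interior value of its range in both directions. So its distribution has density at least $\frac1{\kappa-n}$ on the first set, and at least $\frac1{\kappa-n}+\frac1n$ on the second. For $\tilde a=\tilde c+nu$ these are equalities. Hence the distribution function of $a$ minus that of $\tilde a$ changes sign only once, from negative to positive. As the means agree, $\Var(a)\leq\Var(\tilde a)$. Finally
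$$
W(\tilde c)=\tau(\tau-n)u_0(1-u_0)-\frac{\tau^3(2\kappa-n)}{12\kappa^2}
\leq\frac\tau4\Big(\tau-n-\frac{\tau^2}{4n+\vartheta\rho}\Big)=\frac{\tau\,\Theta}{4(4n+\vartheta\rho)}.\qedhere
$$
\end{proof}

\begin{lemma}\label{compare}
Let $\phi$ be a concave Lipschitz function on a closed interval, and let $\psi$ be a quadratic polynomial with $\psi''\leq-2$. Assume that $\phi=\psi$ at the endpoints, and that $\phi\leq\psi+\epsilon$. Then
$$
\textstyle\int(\frac12\phi'^2-\phi)\leq\int(\frac12\psi'^2-\psi)+\epsilon L,
$$
where $L$ is the total variation of $\phi'+\psi'$.
\end{lemma}

\begin{proof}
We have $\int(\psi'^2-\phi'^2)=\int(\psi-\phi)\,d(-\psi'-\phi')\geq2\int(\psi-\phi)-\epsilon L$.
\end{proof}

\section{The proof of Theorem \ref{genus}: the case of a surface $S\equiv H$}

Let $S\equiv H$ be an effective divisor, necessarily integral, such that $d_1=\deg(C\cap S)>0$. In this section $\cO(1)$ means $\cO_X(S)$. Set $\delta=\delta(S)$; by (\ref{delta}) we have $\delta\leq n+1$. Let $\tau$, $\kappa$, $\sigma$ be the sums of $\tau_\eta$, $\kappa_\eta$, $\sigma_\eta$ over the points with $\tau_\eta>0$.

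\begin{proposition}\label{hyperplane}
We have $d_1<n$, $d_1<d$, and $\sigma\leq n+d-d_1$.
\end{proposition}

\begin{proof}
Suppose not. Set $\varepsilon=d-d_1$ if $d_1<n$, and $\varepsilon=0$ otherwise. Consider the integer $\Lambda=2n\big(e(C\cap S)-B(d_1)\big)$. The residual curve satisfies (\ref{bound}), by the minimality of $d$. So (\ref{residual}) gives
\begin{equation}\label{violation}
\Lambda+2\varepsilon(n-d_1)>0.
\end{equation}

\medskip$\bullet$
{\it Step 1. The Frobenius estimate.}

\smallskip
The scheme $(C\cap S)^{[p]}$ lies in $pS$. Remove $S$ from it $p$ times, using (\ref{residual}) and Corollary \ref{blocks} (1). With $c=\sum_\eta c_\eta$ we obtain $\bar c=d_1+O(1/p)$ and $2n\,e(C\cap S)\leq\int_0^1(c^2+2nuc)+O(1/p)$. That is,
\begin{equation}\label{frob}
\Lambda\leq W(c)+O(1/p).
\end{equation}
Lemma \ref{variance} (1), applied to each $c_\eta$, gives $\gamma(u)\leq\sigma u(1-u)$. If $\varepsilon=0$, then $\Lambda\geq1$, and (\ref{W}) forces $\sigma>n$. So in all cases
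\begin{equation}\label{start}
\sigma>n+\varepsilon.
\end{equation}
By Cauchy-Schwarz, $\sigma\leq\tau-\tau^2/2\kappa\leq\min\{\tau,\kappa/2\}$. Writing $\kappa=2n+\rho$ and $\tau=2n-\mu$, we get $\rho\geq1$ and $\mu<n$. From (\ref{sigma}) we also get
\begin{equation}\label{linear}
\kappa>4(\mu+2\varepsilon),\qquad2\delta>3(\mu+2\varepsilon),\qquad4\delta>3(n+\varepsilon).
\end{equation}

\medskip$\bullet$
{\it Step 2. Two consecutive twists of $F$.}

\smallskip
Define Weil divisors $L_0$, $L_1$ on $\tilde S$ by $F\cO_{\tilde S}=\cO(L_0)$ and $F^\vee\cO_{\tilde S}=\cO(L_1)$ in codimension one. Then $\mathfrak T=-L_0-L_1$ is effective of degree $\tau$. Choose $t\in\mathbb Z$ such that $M_1=L_1+(1-t)S$ has degree $\mu_1\in[0,n)$. Let $\mu_0$ be the degree of $M_0=L_0+(t+1)S$. Then $\mu_0+\mu_1=\mu$, so $\mu_0<n$ as well. Set
$$
P_0=\chi(F(t+1)),\quad P_1=\chi(F(t)),\quad N_0=h^0(F(t+1)),\quad N_1=h^0(F^\vee(1-t)).
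$$
The divisors $M_i-S$ have negative degree, and $\omega_S=\cO_S(1)$. Hence $h^0(F(t))=h^2(F(t+1))=0$, and
$$
P_i\leq N_i\leq h^0(\tilde S,M_i).
$$
Set $j=P_0+P_1-2h$ and $z=P_0-P_1$. From $\chi(F(t))=n\binom t2+h-d_1t+e(C\cap S)$ we obtain
\begin{equation}\label{jz}
z=nt-d_1,\qquad\Lambda=jn-z^2,\qquad z\equiv j\pmod2.
\end{equation}

Suppose $\varepsilon=0$. Then $jn>z^2$, so $P_i=h+\frac12(j\pm z)>h-n/8>0$. In particular $\mu\geq0$. The function $c$ is $\kappa$-Lipschitz, because $c_\eta$ is constant when $\tau_\eta=0$. By (\ref{frob}) and Lemma \ref{variance} (2),
\begin{equation}\label{epszero}
\varepsilon=0\quad\implies\quad j\geq1,\qquad1\leq\Lambda\leq\frac{2n-\mu}{16n}\,\Theta\leq\frac\Theta8.
\end{equation}

Suppose $\varepsilon>0$. The divisor $L_1$ is effective, of degree at most $\deg(F^\vee/\cO_S)=d_1<n$. So $t=1$, $z=n-d_1\geq1$ and $N_1\geq1$, and (\ref{violation}) reads $jn>z^2-2z\varepsilon$. By (\ref{linear}) we have $3\varepsilon\leq n+3$. As $n\geq2$, this gives $2\varepsilon\leq n+1$, so $j>-z$ and $P_0>0$. Again $\mu\geq0$, and now (\ref{linear}) gives $3\varepsilon\leq n$. Thus $j>-\varepsilon^2/n\geq-\varepsilon/3$. If $\varepsilon=1$, then $j=0$ would force $z=1$, against (\ref{jz}). We conclude that
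\begin{equation}\label{epspos}
\varepsilon>0\quad\implies\quad j\geq2-\varepsilon.
\end{equation}
In both cases $N_0\geq1$ and $N_1\geq1$.

\medskip$\bullet$
{\it Step 3. Logarithmic vector fields.}

\smallskip
Let $\mathcal T=\ker(T_X\to J(S))$ be Saito's sheaf of logarithmic vector fields \cite{Sa}. It has rank $3$ and $c_1=-S$. It is stable, because subsheaves of $T_X$ of rank $1$ or $2$ have slope $\leq-1/2$. At each $\eta$ we have $\len(A/J)\geq\kappa_\eta-\delta_\eta$. So (L1) gives
$$
\frac n6\geq H\cdot\ch_2(\mathcal T)\geq-c_2(X)\cdot H-\frac n2+\kappa-\delta.
$$
Therefore
\begin{equation}\label{bog}
36h\geq4n+3\kappa-3\delta,\qquad\text{and so}\qquad7n+3\rho\leq36h+3.
\end{equation}

Dualizing, we get $0\to\Omega_X^1\to\mathcal T^\vee\to\mathcal Hom(J,\cO_S)\to0$. By (\ref{piene}) the last sheaf contains $\pi_*\cO(R)$. Hence $h^0(\tilde S,R)\leq N+1$, where $N=h^0(\mathcal T^\vee)$. A globally generated subsheaf of $\mathcal T^\vee$ of rank $\leq2$ has slope $\leq0$ by stability, and so it is trivial. Thus any three independent sections have nonzero determinant in $H^0(\cO_X(S))$. For $N\geq3$ this defines a finite morphism from the Grassmannian $\mathbb G(3,N)$ to $\Ps^{h-1}$. So $3(N-3)\leq h-1$, and
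\begin{equation}\label{logforms}
3\,h^0(\tilde S,R)\leq h+11.
\end{equation}

\medskip$\bullet$
{\it Step 4. One of the following holds:}

\smallskip
(I) $2(N_i-1)\leq\mu_i+\mu_i^2/n$ for $i=0,1$, and $2(\mu+2\varepsilon)\leq n+2$;

(II) $2(N_i-1)\leq\mu_i$ for $i=0,1$;

(III) $N_i-1\leq\mu_i$ for $i=0,1$, and $3\rho\leq h+14$.

\smallskip
In bounding $N_i$ we may assume $N_i\geq2$, and then $1\leq\mu_i<n$. Let $M$ be the moving part of $|M_i|$ on $Y$. By the Hodge index theorem, $M^2\leq\mu_i^2/n<\mu_i$. If $|M|$ is composed with a pencil, then $M\equiv a\Gamma$, with $\Gamma$ a moving curve and $a\geq N_i-1$. Otherwise its image is a nondegenerate surface, so $N_i\leq M^2+2$. Thus $N_i-1\leq\mu_i$ always.

\smallskip
(a) {\it Assume that $K_Y+H$ is nef.} By (\ref{linear}), $K_Y\cdot H=n-2\delta<0$. So $Y$ is birationally ruled and $K_Y^2\leq9$. From $(K_Y+H)^2\geq0$ we get $4\delta\leq3n+9$, and (\ref{linear}) gives the last inequality of (I).

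In the case of a pencil it suffices to show that $H\cdot\Gamma\geq2$. If $H\cdot\Gamma=1$, then $\Gamma^2=0$, and $(K_Y+H)\cdot\Gamma$ is odd, hence positive. The class $H-\frac n2\Gamma$ has square zero and positive degree, so its product with $K_Y+H$ is nonnegative. This gives $2n-2\delta\geq n/2$, against (\ref{linear}).

If $|M|$ is not composed with a pencil, then $\mu_i>M^2\geq1$. Its general member is integral, because its degree is less than $p$. On this curve, Clifford's theorem and Riemann-Roch give
$$
2(N_i-1)\leq M^2+\max\{2,-K_Y\cdot M\}\leq\mu_i^2/n+\mu_i.
$$
So (I) holds.

\smallskip
(b) {\it Assume that $Y=\Ps^2$.} By (\ref{piene}), $\rho\leq2+R\cdot H\leq h^0(R)+1$. By (\ref{logforms}), (III) holds.

\smallskip
(c) {\it Assume that $Y$ is a scroll.} Then $2\delta=2n+2-2q$, and $\mathfrak C\cdot\ell\leq3$, with equality if $Y=\tilde S$. Let $r$ be the degree of the vertical part of $R$. If no horizontal component of $R$ lies over a point with $\tau_\eta>0$, then $\rho\leq2-2q+r\leq h^0(R)+1$, and (III) holds.

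Otherwise let $\Gamma$ be such a component. By (\ref{conductor}), along $\Gamma$ we have $a=m=2$, the curve $\Gamma$ is a section, and $R\cdot\ell=1$. Moreover $\Gamma$ is the only curve over its image, and $\operatorname{ord}_\Gamma\mathfrak C=2\delta_\eta=2$.

If $Y\neq\tilde S$, a contracted curve is numerically a positive multiple of $H-n\ell$. So $R\cdot H\geq\Gamma\cdot H\geq n$. Riemann-Roch gives $h^0(R)\geq2R\cdot H-n+2-2q\geq\rho$, and again (III) holds.

If $Y=\tilde S$, the horizontal part of $\mathfrak C$ is $2\Gamma+\Gamma'$, with $\Gamma'$ another section. We have $\mathfrak T\geq2\Gamma$, $M_i\cdot\ell\geq0$, and $(M_0+M_1)\cdot\ell=2-\mathfrak T\cdot\ell$. So $M_i\cdot\ell=0$, and $\Gamma'$ does not occur in $\mathfrak T$. Hence $F$ is free at the generic point $\eta'$ of $\pi(\Gamma')$, and every nonzero section of $F(t+1)$ or $F^\vee(1-t)$ is a generator there. The ratio of two sections of either sheaf is therefore a function on the base curve, and a unit of $\cO_{S,\eta'}$. By (\ref{conductor}), along $\Gamma'$ we have $a=1$ and $m=2$. So either a fibre lies over $\eta'$, and all the ratios are constant, or $\Gamma'\to\pi(\Gamma')$ has degree $2$, and all the ratios factor through this map. In both cases (II) holds.

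\medskip$\bullet$
{\it Step 5. The cases (I) and (II) cannot occur.}

\smallskip
First let $\varepsilon>0$, and set $\mu^*=\mu+2\varepsilon$. In case (I) we have $\mu<n/2$, so in both cases $2(2h+j)-4\leq\frac32\mu$. By (\ref{epspos}), $4h\leq\frac32\mu^*-1$. On the other hand (\ref{bog}), (\ref{linear}) and $n\geq\delta-1$ give
$$
36h\geq3\kappa+\delta-4>\tfrac{27}2\mu^*-1,
$$
a contradiction.

Now let $\varepsilon=0$. Since $\vartheta<3/2$, (\ref{epszero}) gives $\mu^2+8\leq\frac32\rho(n-\mu)$. By (\ref{bog}), $3\rho+7(n-\mu)\leq36h+3-7\mu$. The inequality between arithmetic and geometric means yields
$$
36h+3-7\mu\geq\sqrt{56(\mu^2+8)}>\tfrac{37}5\mu+3.
$$
So $5h\geq2\mu+1$. The first inequality also shows that $\mu\leq1$ if $h=1$. In case (II) we have $\mu\geq4h-2$, which is incompatible with these two facts.

In case (I), notice that $P_i\geq2$ implies $\mu_i\geq2$. Suppose that one $P_i$ equals $1$. The other one is at least $2h$, and $jn>z^2=(2h+j-2)^2\geq8j(h-1)$. As $7n\leq36h$, we get $h\leq2$. If $h=1$, then $\mu\geq2$, which was excluded. If $h=2$, then $n\geq9$ and $\mu\leq4$, and (I) gives the false inequality $6\leq4+16/9$.

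So both $P_i$ are at least $2$. Then $\mu\geq4$, $h\geq2$, and (I) gives
$$
4h-2\leq\mu+\frac{(\mu-2)^2+4}n\leq\frac{3\mu-3}2+\frac5{2\mu-2}.
$$
Together with $5h\geq2\mu+1$ this implies $(\mu+3)(\mu-1)\leq25$, so $\mu=4$. But then the right hand side is less than $6$.

\medskip$\bullet$
{\it Step 6. The case (III) cannot occur with $\varepsilon>0$.}

\smallskip
By (\ref{epspos}) we have $\mu\geq2h+j-2\geq2h-\varepsilon$. So $\tau\leq\tau_1+\varepsilon-1$, where $\tau_1=2n-2h+1\in[0,\kappa]$. The function $\xi-\xi^2/2\kappa$ is increasing and $1$-Lipschitz on $[0,\kappa]$. Hence (\ref{start}) implies $\tau_1-\tau_1^2/2\kappa>n+1$. With $w=\rho-2$ this reads
\begin{equation}\label{six}
w(2n+w+2)>(w+2h+1)^2.
\end{equation}
Here $w\geq1$, $h\geq3w-8$ by (III), and $7n\leq36h-3w-3$ by (\ref{bog}). Eliminating $n$ we obtain
$$
28h^2-(44w-28)h+6w^2+6w+7<0.
$$
This is false for $w\geq5$, since then $28(h+1)\geq44w$. For $w\leq4$ the only solutions are $(h,w)=(2,3)$ and $(4,4)$. They give $n\leq8$ and $n\leq18$ respectively, and (\ref{six}) would require $63>64$ or $168>169$.

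\medskip$\bullet$
{\it Step 7. The case (III) cannot occur with $\varepsilon=0$.}

\smallskip
We use (\ref{jz}), (\ref{epszero}), (\ref{bog}), and the inequalities $2h+j-2\leq\mu<n$ and $3\rho\leq h+14$.

Suppose $n\leq5$. Then $h\leq2$ and $\rho\leq5$, so $8\Lambda\leq\frac{15}2(n-j)-j^2$. This excludes $j\geq3$. It excludes $j=1$, where $\Lambda=n-1$. For $j=2$ it forces $n=5$ and $\Lambda\leq2$, whereas $10-z^2\in\{6,10\}$.

So $n\geq6$. Then $h\geq2$ and $\rho\leq n$, so $\vartheta\leq7/5$. With $i=\min\{j,3\}$ we get
\begin{align*}
\Theta&\leq\frac\rho5(22h+17-7i-3\rho)-(2h+i-2)^2\\
&\leq\frac{(h+14)(21h+3-7i)}{15}-(2h+i-2)^2,
\end{align*}
because the first expression increases with $\rho$ for $3\rho\leq h+14$.

\smallskip
(a) If $j\geq3$, then $15\Theta\leq-39h^2+216h-267$, so $\Theta<3$, against (\ref{epszero}).

\smallskip
(b) If $j=2$, then $15\Theta\leq-39h^2+283h-154$, so $\Theta<24$. As $\Lambda$ is even, $\Lambda=2$. Then $\Theta\geq16$, which gives $h\leq5$, $\rho\leq6$ and $n\leq25$. Since $2n-2$ is a square, $n=9$ or $n=19$. If $(n,h)=(9,2)$ or $(19,4)$, then $\rho\leq4$ and $\Theta\leq12$. In the remaining cases, $n=9$ with $h\geq3$ and $n=19$ with $h=5$, we have $\Theta<0$.

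\smallskip
(c) If $j=1$, then $15\Theta\leq-39h^2+350h-71$. So $\Theta<48$, $\Lambda\leq5$, $h\leq8$ and $n\leq41$. Since $n=z^2+\Lambda$ with $z$ odd, the possibilities are the following.
$$
\begin{array}{c|c|c|c|c}
n&\Lambda&h&\rho\leq&\Theta\leq\\ \hline
6&5&2,3&5&12\\
10&1&2&1&1\\
10,\dots,14&n-9&3&5&7n-60\\
10,\dots,14&n-9&4,\dots,8&7&\frac{49}5(n-7)-49\\
26,\dots,30&n-25&6&6&\frac{42}5(n-11)-121\\
26,\dots,30&n-25&7,8&7&0
\end{array}
$$
In every row but the third we have $\Theta<8\Lambda$. In the third row $\mu\geq5$, and $(2n-5)(7n-60)<16n(n-9)$ for $n\geq10$. So each row contradicts (\ref{epszero}).
\end{proof}

\section{The proof of Theorem \ref{genus}: the case of an arbitrary divisor}

Set $n'=n+\frac12$. We call a real number $a\geq d+n$ {\it admissible} if the equation $as-n's^2=d$ has real roots, and its smaller root $s_0$ is at most $3/2$. We then define a concave function by
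$$
T(s)=as-n's^2=\frac{ds}{s_0}+n's(s_0-s)\quad\text{for }0\leq s\leq s_0,\qquad T(s)=d\quad\text{for }s\geq s_0.
$$

\begin{proposition}\label{divisors}
Let $a$ be admissible and $O(1)$. For every effective divisor $D\equiv psH$ we have
$$
\Phi(D)\leq p^2T(s)+O(p).
$$
\end{proposition}

\begin{proof}
Since $\Phi\leq p^2d$, the function $\Phi(D)-p^2T(s)$ has a maximum, which we may assume positive. Let $D$ attain it, with $s$ as small as possible. Then $0<s<s_0$.

Suppose that $D\geq pS$ for some surface $S$. Since $s<2$, we have $S\equiv H$. By subadditivity and Proposition \ref{hyperplane},
$$
\Phi(D)-\Phi(D-pS)\leq p^2\deg(C\cap S)<p^2n'\leq p^2\big(T(s)-T(s-1)\big),
$$
against maximality. So all multiplicities of $D$ are less than $p$.

Let $S=S_1+\dots+S_r$ be the support of $D$, with $S_i\equiv k_iH$ and $k=\sum k_i$. Denote by $\kappa_C(S)$ the sum of $\kappa_\eta(S)$ over the generic points of $C$. Lemma \ref{derivation} (1) and the choice of $D$ give
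\begin{equation}\label{second}
\kappa_C(S)>p^2\big(2T(s)-T(s-k/p)-T(s+k/p)\big).
\end{equation}
Since $s<s_0$, the right hand side is at least $n'k^2$. By (\ref{large}), $k<2bn$. If $s+k/p>s_0$, then $T(s)=d-O(1/p)$ and we are done. Otherwise (\ref{second}) reads
\begin{equation}\label{kbig}
\kappa_C(S)>2nk^2+k^2.
\end{equation}
By (\ref{large}) we now have $k<b$, so (\ref{cusp}) applies. By the Leibniz rule, $\kappa_C(S)\leq\sum\kappa_C(S_i)+n\sum k_i(k-k_i)$.

\smallskip$\bullet$
First case: $k\geq3$. From (\ref{cusp}) and (\ref{delta}) we get
$$
\kappa_C(S_i)\leq3\delta(S_i)\leq2nk_i^2+\tfrac12nk_i(3-k_i)+3\leq2nk_i^2+nk_i(k-k_i)+3.
$$
Thus $\kappa_C(S)\leq2nk^2+3r$, against (\ref{kbig}).

\smallskip$\bullet$
Second case: $k=r=2$. By Proposition \ref{hyperplane}, the cusps of $S_i$ lying on $C$ have total degree at most $n-1$. So $\kappa_C(S_i)\leq\frac83(n+1)+\frac13(n-1)<3n+3$. Thus $\kappa_C(S)\leq8n+4$, against (\ref{kbig}).

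\smallskip$\bullet$
Third case: $k=2$ and $r=1$. Set $u=s/2$ and $u_0=s_0/2\leq3/4$, so that $D=puS$. Let $l_\eta\geq1$ be the length of $C$ at $\eta$. Since $c_\eta$ is $\kappa_\eta$-Lipschitz and $\Phi_\eta\leq p^2l_\eta$, by (\ref{cusp}) we have
\begin{equation}\label{quadric}
p^{-2}\Phi_\eta(D)\leq l_\eta\frac u{u_0}+\frac43\delta_\eta\,u(u_0-u)+O(1/p)
\end{equation}
if $\eta$ is not a cusp. At a cusp, Lemma \ref{variance} (1) gives the bound $l_\eta u+\frac43u(1-u)+O(1/p)$. As $l_\eta/u_0\geq4/3$, this implies (\ref{quadric}) too. Summing, and using $\delta(S)\leq3n+1<3n'$, we get the claim.

\smallskip$\bullet$
Fourth case: $k=1$. Here $s<1$. By Lemma \ref{variance} (1) and Proposition \ref{hyperplane}, up to $O(1/p)$ we have
$$
p^{-2}\Phi(D)\leq d_1s+\sigma s(1-s)\leq(d+n)s-(n+d-d_1)s^2\leq T(s).\qedhere
$$
\end{proof}

\section{The end of the proof of Theorem \ref{genus}}

Set $x=d/n$. Below, $a$ is always an explicit function of $d$ and $n$.

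\begin{proposition}\label{energy}
If $a$ is admissible, then $e(C)\leq ad/2n$. If moreover $a\sqrt x-n'x=d$, then
$$
e(C)\leq x^{3/2}\Big(n+\frac{2n+1}{24n}\Big).
$$
\end{proposition}

\begin{proof}
Set $Z_0=C^{[p]}$. Given a nonempty $Z_i$ of degree $ny_i^2$, choose an integral surface $S_i\equiv k_iH$ which maximizes $c_i=\deg(Z_i\cap S_i)/k_in$. If $c_i\geq y_i$, let $Z_{i+1}$ be the residual curve, which is again pure. The process stops at some $Z_N$, which is either empty or as in Corollary \ref{blocks} (2).

Let $\phi:[0,s_1]\to[0,x]$ be the piecewise linear function with $\phi(0)=0$ which has slope $c_i/p$ on an interval of length $k_i/p$ for $i=0,\dots,N-1$, and then slope $y_N/p$ on an interval of length $y_N/p$. Then $\phi$ is concave, $\phi(s_1)=x$, and $\phi'\geq\sqrt{x-\phi}$. In particular $s_1\leq2\sqrt x$. By (\ref{residual}) and Corollary \ref{blocks},
\begin{equation}\label{E}
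\frac{e(C)}n\leq\mathcal E(\phi)+O(p^{-1/2}),\qquad\text{where}\quad\mathcal E(\phi)=\int\Big(\frac12\phi'^2+x-\phi\Big).
\end{equation}
We call {\it vertices} the points $(k_0+\dots+k_{i-1})/p$, for $0\leq i\leq N$. At such a point $np^2\phi=\Phi(S_0+\dots+S_{i-1})$, so $n\phi\leq T+O(1/p)$ by Proposition \ref{divisors}. Applied to the first nonzero vertex, if there is one, this shows that $\phi'=O(1)$.

\smallskip
Next we shorten $\phi$. Set $y=\sqrt{x-\phi}$ and $\zeta(s)=s+y(s)$. The function $\zeta$ is concave on each linear piece of $\phi$, and takes the same value at $s_1$ and at the last vertex. So it attains its minimum at a vertex $s_2$. We claim that
\begin{equation}\label{tail}
\int_{s_2}^{s_1}\Big(\frac12\phi'^2+x-\phi\Big)\leq y(s_2)^3.
\end{equation}
Set $y_*(s)=\min_{[s,s_1]}\zeta-s$, so that $0\leq y_*\leq y$. On each interval where $y_*<y$ we have $y_*'=-1$. By Lemma \ref{compare}, the integral does not decrease when $\phi$ is replaced by $x-y_*^2$. Almost everywhere $w=-y_*'$ lies in $[\frac12,1]$, because $s+y_*$ is nondecreasing and $\phi'\geq y$. The new integrand is $y_*^2(2w^2+1)\leq3y_*^2w$, which proves (\ref{tail}).

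Let $\tilde\phi$ agree with $\phi$ up to $s_2$, continue with slope $y(s_2)$ until it reaches $x$, and then remain constant. It is concave, it reaches $x$ at $\zeta(s_2)\leq\zeta(0)=\sqrt x$, and $\mathcal E(\phi)\leq\mathcal E(\tilde\phi)$ by (\ref{tail}). Since $d-T(s)\geq n(s_0-s)^2$ for $s\leq s_0$, we have $\zeta(s_2)\geq s_0-O(p^{-1/2})$. By the concavity of $T$, it follows that $n\tilde\phi\leq T+O(p^{-1/2})$ everywhere.

\smallskip
Let $\psi(s)=xs/\bar s+\lambda s(\bar s-s)$, with $\bar s\geq\sqrt x$, $\lambda\geq1$, and $n\psi\geq T$ on $[0,\bar s]$. By (\ref{E}) and Lemma \ref{compare},
$$
\frac{e(C)}n\leq\frac x2\Big(\frac x{\bar s}+\bar s\Big)+\frac{\lambda(\lambda-1)}6\,\bar s^3+O(p^{-1/2}).
$$
For the first assertion take $n\psi=as-ns^2$, with $\bar s$ the larger root of $n\psi=d$. For the second take $n\psi=as-n's^2$ and $\bar s=\sqrt x$. Since $e(C)$ is an integer, the error term may be dropped.
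\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
We show that $e(C)\leq B(d)$, against the choice of $C$.

\smallskip$\bullet$
First case: $(d-n)^2\geq2d$. Take $a=d+n$, so that $a^2\geq4n'd$. If $d\leq\frac94n'$, then $s_0\leq\sqrt{d/n'}\leq3/2$. Otherwise the integer $d$ is at least $\frac32n+\frac94$, so $\frac32a-\frac94n'\geq d$, and again $s_0\leq3/2$. Thus $a$ is admissible, and $e(C)\leq ad/2n=B(d)$.

\smallskip$\bullet$
Second case: $(d-n)^2<2d$ and $x>9/4$. Then $(n,d)=(1,3)$ or $(2,5)$. The number $a=\frac23d+\frac32n'$ is admissible, and gives $e(C)\leq51/8$ and $e(C)\leq425/48$ respectively. So $e(C)\leq6=B(3)$ in the former case, and $e(C)\leq8<B(5)$ in the latter.

\smallskip$\bullet$
Third case: $(d-n)^2<2d$ and $s=\sqrt x\leq3/2$. Take $a=2ns+s/2$. We have $as-n's^2=d$, and
$$
d+n-2ns=\frac{(d-n)^2}{(\sqrt d+\sqrt n)^2}<\frac{2d}{4\sqrt{dn}}=\frac s2.
$$
So $a$ is admissible. Set $w=d-n$ and $I=2e(C)-3d+n$. The inequality $e(C)>B(d)$ means $nI\geq w^2+1$. The second bound of Proposition \ref{energy} becomes
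$$
I\leq\frac{2s+1}{(s+1)^2}\cdot\frac{w^2}n+\frac{2n+1}{12n}s^3\leq\frac{2s+1}{(s+1)^2}\Big(I-\frac1n\Big)+\frac{2n+1}{12n}s^3.
$$
If $s\leq1$, this gives $I<s(s+1)^2/4\leq1$, which is impossible. If $s\geq1$, then $\frac{2s+1}{(s+1)^2}\leq\frac34$ and $s^3\leq2s^2-1=1+2w/n$. As $w/n\leq5/4$, we obtain
$$
2n+w^2+10\leq3nI+9\leq(2n+1)s^3\leq2n+4w+\tfrac72,
$$
which is false for every $w$.
\end{proof}

\section{The proof of Theorem \ref{GV}}

\begin{proof}[Proof of Theorem \ref{GV}]
We return to the complex threefold $X$, and follow the argument of \cite{LR,Liu}. A stable pair of degree $d$ with support $C$ has Euler characteristic at least $\chi(\cO_C)$, which is at least $-B(d)$ by Theorem \ref{genus}. So the coefficient of $t^d$ in the generating series $\mathsf{PT}(q,t)$ of stable pair invariants has order $\geq-B(d)$ in $q$. Since $B$ is superadditive, the same holds for $\log\mathsf{PT}(q,t)$. By the Gromov-Witten/pairs correspondence \cite{Pa},
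$$
\log\mathsf{PT}(q,t)=\sum_{g\geq0}\sum_{d,r\geq1}\GV_{g,d}\frac{(-1)^{g-1}}r\Big((-q)^{r/2}-(-q)^{-r/2}\Big)^{2g-2}t^{rd},
$$
and for each $d$ only finitely many $\GV_{g,d}$ are nonzero \cite{DIW}.

We argue by induction on $d$. The terms with $r\geq2$ in the coefficient of $t^d$ have order $\geq-rB(d/r)\geq-B(d)$. If $g$ is the largest genus with $\GV_{g,d}\neq0$, the sum of the terms with $r=1$ has order exactly $1-g$. Therefore $g-1\leq B(d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFKPS} S. Alexandrov, S. Feyzbakhsh, A. Klemm, B. Pioline, T. Schimannek, {\it Quantum geometry, stability and modularity}, Commun. Number Theory Phys. 18 (2024).

\bibitem{BMS} A. Bayer, E. Macr\`i, P. Stellari, {\it The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds}, Invent. Math. 206 (2016), 869--933.

\bibitem{BMT} A. Bayer, E. Macr\`i, Y. Toda, {\it Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities}, J. Algebraic Geom. 23 (2014), 117--163.

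\bibitem{DI} P. Deligne, L. Illusie, {\it Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.

\bibitem{DRS1} V. Di Gennaro, A. Rapagnetta, P. Sabatino, {\it On the genus of a curve in a projective $3$-fold}, arXiv:2601.17852.

\bibitem{DRS2} V. Di Gennaro, A. Rapagnetta, P. Sabatino, {\it The genus of a curve on Calabi-Yau threefolds}, arXiv:2610.25065.

\bibitem{DIW} A. Doan, E.-N. Ionel, T. Walpuski, {\it The Gopakumar-Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem{HKQ} M.-x. Huang, A. Klemm, S. Quackenbush, {\it Topological string theory on compact Calabi-Yau: modularity and boundary conditions}, Lecture Notes in Phys. 757, Springer, 2009, 45--102.

\bibitem{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{La1} A. Langer, {\it Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

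\bibitem{La2} A. Langer, {\it Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004), 571--586.

\bibitem{LLPZ} C. Li, Z. Liu, A. Perry, X. Zhao, {\it Generalized Bogomolov-Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem{Liu} Z. Liu, {\it Castelnuovo bound for curves in projective 3-folds}, arXiv:2407.20161.

\bibitem{LM} Z. Liu, T. Mao, {\it Tilt-stability on singular schemes and Bogomolov-Gieseker-type inequalities}, arXiv:2605.13808.

\bibitem{LR} Z. Liu, Y. Ruan, {\it Castelnuovo bound and higher genus Gromov-Witten invariants of quintic 3-folds}, arXiv:2210.13411.

\bibitem{MS} E. Macr\`i, B. Schmidt, {\it Derived categories and the genus of space curves}, Algebr. Geom. 7 (2020), 153--191.

\bibitem{MR} V. B. Mehta, A. Ramanathan, {\it Homogeneous bundles in characteristic $p$}, Lecture Notes in Math. 997, Springer, 1983, 315--320.

\bibitem{Mo} P. Monsky, {\it Mason's theorem and syzygy gaps}, J. Algebra 303 (2006), 373--381.

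\bibitem{Pa} J. Pardon, {\it Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948.

\bibitem{Pi} R. Piene, {\it Ideals associated to a desingularization}, Lecture Notes in Math. 732, Springer, 1979, 503--517.

\bibitem{Re} N. Rekuski, {\it An asymptotic $\Gamma$-BMT inequality}, arXiv:2610.31399.

\bibitem{Sa} K. Saito, {\it Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980), 265--291.

\end{thebibliography}

\end{document}
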